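\documentclass[12pt]{amsart}
\usepackage{amsthm,amssymb,amsmath,fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem~A}
\newtheorem*{thmB}{Theorem~B}
\newtheorem*{thmC}{Theorem~C}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Berk}{\mathbf{P}^1}
\newcommand{\Rat}{\mathrm{Rat}}
\newcommand{\Md}{\mathrm{M}_d}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title{Degenerations of Pressure and Dimension for Rational Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

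\begin{abstract}
For an arbitrary sequence of rational maps of degree $d$, we show that the positive part of the geometric pressure at any exponent $s\geq 1$ converges, along an ultrafilter, to the growth rate of a sum over the rescaling limits of the sequence. Nothing is assumed about the critical orbits. For a 1-parameter family the limit is unique and is read from the repelling type~II cycles on the Berkovich projective line. If the family is hyperbolic and its Julia sets are not Cantor sets, this computes the limit of their Hausdorff dimension. We also find all limits at infinity of the dimension of the measure of maximal entropy, and we deduce that Zdunik's characterization of Latt\`es maps is stable exactly when $d$ is not a square.
\end{abstract}

\maketitle

\section{Introduction}

Let $f_k$ be a sequence in the space $\Rat_d$ of rational maps of degree $d\geq 2$, possibly diverging in the moduli space $\Md$ of conjugacy classes. DeMarco and Faber \cite{DF} asked how much of the dynamics of $f_k$ can be recovered from a limiting system, and they gave an answer for the measure of maximal entropy. They also pointed out that their limit forgets dimension: the maximal measures of a flexible Latt\`es family are 2-dimensional, yet they converge to a sum of atoms. This article is about what happens to dimension.

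The limiting system of \cite{DF} is a rational map on a Berkovich projective line. It is now available for arbitrary sequences, and it gives the rate at which Lyapunov exponents blow up \cite{Favre,Luo,FG1}. But the dimension of an ergodic measure is its entropy divided by its exponent. Positive dimension is therefore carried by orbits whose exponents stay bounded, and the rate of blow-up does not measure these. We will see that they are governed by the \emph{complex} limits of the sequence, the rescaling limits studied by Epstein \cite{Epstein} and Kiwi \cite{Kiwi}.

The dimension theory of a rational map $f$ is encoded in its \textbf{geometric pressure}
$$P(f,s)=\sup_\nu\,\big(h(\nu)-s\,\chi(\nu)\big),$$
where $\nu$ runs over the invariant probability measures on the Julia set $J(f)$, with entropy $h(\nu)$ and Lyapunov exponent $\chi(\nu)$. We write $P^+=\max\{P,0\}$.

As in \cite{Luo,FG2}, we avoid repeated extraction of subsequences by fixing a nonprincipal ultrafilter. All limits in $k$ are taken along it, and ``for most $k$'' means for all $k$ in one of its members. A \textbf{frame} is a sequence $M=(M_k)$ of M\"obius transformations. Two frames are identified if $M'_k\circ M_k^{-1}$ converges to a M\"obius transformation. For each $n\geq 1$, the maps $M_k\circ f_k^n\circ M_k^{-1}$ converge outside a finite set to a rational map $g_{M,n}$. Let $\RR_n$ be the set of frames for which $\deg g_{M,n}\geq 2$; the corresponding maps $g_{M,n}$ are the \textbf{rescaling limits}. Put
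$$\Sigma_n(s)=\sum_{M\in\RR_n}e^{P(g_{M,n},\,s)}\qquad\text{and}\qquad p(s)=\limsup_{n\to\infty}\frac1n\log^+\Sigma_n(s).$$
Our first main result says that, for $s\geq1$, the rescaling limits account for all of the pressure.

\begin{thmA}
For every sequence $f_k$ in $\Rat_d$ and every $s\geq 1$,
$$\lim_k P^+(f_k,s)=p(s).$$
\end{thmA}

A meromorphic family $\{f_t: t\in\D\}$, of degree $d$ for $t\neq0$, defines one rational map $f$ on the Berkovich line $\Berk_\LL$, where $\LL$ is the completed field of Puiseux series in $t$. At a type~II point $\zeta$ fixed by $f^n$, the reduction $T_\zeta f^n$ is a complex rational map, and $\zeta$ is repelling if this map has degree at least $2$. Our second result computes the limit from these data.

\begin{thmB}
For every meromorphic family $f_t$ and every $s\geq 1$,
$$\lim_{t\to0}P^+(f_t,s)=\limsup_{n\to\infty}\frac1n\log^+\sum_{\zeta}e^{P(T_\zeta f^n,\,s)},$$
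where $\zeta$ runs over the repelling type~II fixed points of $f^n$. Let $s_*$ be the least $s\geq1$ at which the right side vanishes. If $f_t$ is hyperbolic for all $t\neq 0$, then
$$\lim_{t\to 0}\,\max\{1,\dim_H J(f_t)\}=s_*.$$
\end{thmB}

\begin{remark}
A monomial limit $z^{\pm\delta}$ contributes $\delta^{1-s}\leq1$ to $\Sigma_n(s)$. Such limits matter because there can be exponentially many of them. For $z^a+t/z^b$ with $1/a+1/b<1$ there is one for each word of length $n$ in two letters, and $\Sigma_n(s)=(a^{1-s}+b^{1-s})^n$. In general, $p(s)$ combines the pressures of the individual limits with eigenvalues of weighted Thurston matrices of the kind studied in \cite{HP}.
\end{remark}

\begin{remark}
We do not treat $0<s<1$. In particular, Theorem~B does not determine the limiting dimension of Cantor Julia sets when it is at most $1$; for all other Julia sets the maximum with $1$ has no effect. Passing from pressure to dimension requires some expansion even inside $\Rat_d$, because of parabolic implosion \cite{DSZ}. Corollary~\ref{cor:dim} gives a condition weaker than hyperbolicity that also applies to sequences.
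\end{remark}

Our third result returns to the measure of maximal entropy $\mu_f$. Ma\~n\'e showed that its dimension equals $\log d/L(f)$, where $L(f)=\chi(\mu_f)$, and that it is continuous on $\Md$ \cite{Mane}. Zdunik showed that it equals $2$ exactly for Latt\`es maps \cite{Zdunik}. Call a partition $\dd=(d_1,\dots,d_m)$ of $d$ \textbf{admissible} if $m\geq 2$ and $\sum 1/d_i\leq 1$, and put
$$\ell(\dd)=\frac1d\sum_i d_i\log d_i,\qquad \Delta_d=\max_{\dd\text{ admissible}}\frac{\log d}{\ell(\dd)}.$$
There is no admissible partition of $2$ or $3$, and we set $\Delta_2=\Delta_3=0$.

\begin{thmC}
Fix $d\geq2$.
\begin{enumerate}
\item The accumulation values of $\dim\mu_f$ at infinity in $\Md$ form the interval $[0,\Delta_d]$.
\item Along a meromorphic family that diverges in $\Md$, the dimension $\dim\mu_{f_t}$ converges to $0$ or to $\log d/\ell(\dd)$ for an admissible $\dd$. All of these limits occur.
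\item If $d$ is not a square, every sequence with $\dim\mu_{f_k}\to2$ has a subsequence converging in $\Md$ to a Latt\`es map. If $d$ is a square, there is a divergent family of maps with a superattracting fixed point along which the dimension tends to $2$.
\end{enumerate}
\end{thmC}

Limits of dimension were known in special situations. McMullen proved continuity theorems at geometrically finite maps in $\Rat_d$ \cite{McM}. Qiu and Yang computed the limit for explicit degenerating families whose Julia sets are Cantor sets of circles \cite{QY}. Dang and Mehmeti found the rate at which the dimension tends to zero for degenerating Schottky groups \cite{DM}. The organization of rescaling limits is described in \cite{Kiwi,FG2}, and monomial limits arising from invariant annuli appear in \cite{Luo}. For a single map, pressure is approximated by horseshoes \cite{PRS04}; the proof of Theorem~A shows that their periods can be bounded uniformly over all of $\Rat_d$ (Corollary~\ref{cor:unif}). Theorem~C starts from the classification of non-Archimedean maps with zero Lyapunov exponent by Favre and Rivera-Letelier \cite{FRL} (see also \cite{Luo}). What we add is the value of the complex exponent.

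The proof of Theorem~A has three steps.

\medskip\noindent
\textbf{Step 1. Rescaling limits produce horseshoes.} All but polynomially many frames in $\RR_n$ are monomial and lie in long annuli that separate the postcritical set. The frames in a common annulus fit together into one horseshoe. This gives the lower bound; see Sections~\ref{sec:prelim} and~\ref{sec:lower}.

\medskip\noindent
\textbf{Step 2. Estimates for bounded time.} The complement of the critical values is covered by long annuli and by boundedly many small disks. In \S\ref{sec:deep} and \S\ref{sec:disk} we bound the backward orbits of bounded length that start deep in an annulus, or that return to one of the disks, in terms of $\Sigma_n(s)$.

\medskip\noindent
\textbf{Step 3. Exchanging the limits.} The pressure of $f_k$ involves arbitrarily long orbits, which may pass very close to the critical points. In \S\ref{sec:free} and \S\ref{sec:proofA} we cut every backward orbit into pieces covered by Step~2 and pieces that shadow a critical orbit. The latter are few, and the constants do not depend on $k$. The counting of inverse branches goes back to \cite{Lyubich,FLM}, and the decomposition is in the spirit of \cite{Hofbauer,GS}.

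\medskip
Theorems~B and~C are proved in Sections~\ref{sec:families} and~\ref{sec:measure}.

\section{Horseshoes, frames, and long annuli}
\label{sec:prelim}

In this section we collect the complex-analytic tools. Through Section~\ref{sec:upper}, the sequence $f_k$ and the exponent $s\geq1$ are fixed, and we write $\Sigma_n$ and $p$ for $\Sigma_n(s)$ and $p(s)$.

\subsection{Pressure and horseshoes}
For every rational map $g$ of degree at least $2$, the pressure agrees with the tree pressure and the hyperbolic pressure \cite{P99,PRS04}. We use these equalities in the following form.
\begin{itemize}
\item[(P1)] For Lebesgue almost every $x$, with derivatives taken in the spherical metric,
$$P(g,s)=\limsup_{n\to\infty}\frac1n\log\sum_{g^n(y)=x}|Dg^n(y)|^{-s}.$$
\item[(P2)] If $0\leq q<P(g,s)$, there are a round disk $D\subset\C$, an integer $N$, and distinct branches $\varphi_1,\dots,\varphi_l$ of $g^{-N}$ defined near $\overline D$, such that $\varphi_i(\overline D)\subset D$, $\sup_D|\varphi_i'|\leq\frac12$, and $\sum_i\inf_D|\varphi_i'|^s>e^{Nq}$. Necessarily $l\geq2$.
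\end{itemize}
In (P2), the disk is centered on a transitive expanding repeller of pressure greater than $q$, and the branches follow that repeller.

Let $U$ be, in some M\"obius coordinate, either a round disk $U\Subset\C$ with the metric $|dz|$ or a round annulus $U\Subset\C^*$ centered at $0$ with the metric $|dz|/|z|$. We call $U$ a \textbf{horseshoe} for $g$ of period $n$ and weight $\lambda$ if, in this metric,
$$\sum_{y\in U,\ g^n(y)=x}|Dg^n(y)|^{-s}\geq\lambda\qquad\text{for all }x\in U.$$
Iterating this inequality and applying (P1) gives
\begin{equation}\label{eq:horse}
\lambda\leq e^{nP(g,s)}.
\end{equation}

\subsection{Limits in a frame}
A sequence $F_k$ of rational maps of fixed degree converges to a rational map $G$, locally uniformly outside a finite set of \textbf{holes} \cite{DeMarco}.

\begin{lem}\label{lem:regular}
Suppose that $G$ is nonconstant and that $G(x)$ is not a limit of critical values of $F_k$. Then $x$ is not a critical point of $G$, and $F_k(x_k)\to G(x)$ whenever $x_k\to x$.
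\end{lem}

\begin{proof}
Let $D$ be a small disk about $G(x)$ whose closure contains no critical value of $F_k$ for most $k$. Let $\gamma$ be the small loop of $G^{-1}(\partial D)$ around $x$. It avoids the holes, so for most $k$ there is a nearby loop $\gamma_k$ of $F_k^{-1}(\partial D)$ of the same degree. One side of $\gamma_k$ is mapped bijectively onto $D$, so the degree is $1$. That side contains $x$, since on the other side $F_k$ takes values outside $\overline D$. Finally, $D$ is arbitrarily small.
\end{proof}

\subsection{Long annuli}
For $b\in\C$ and an open interval $I$, possibly infinite, put
$$R(b,I)=\{z:\log|z-b|\in I\}.$$
We call $\log|z-b|$ the \textbf{height} of $z$. An annulus or Jordan curve in $\C$ \textbf{encloses} the points of its bounded complementary component.

\begin{lem}\label{lem:annulus}
For each $\eps>0$ there is $K_0$ with the following property. Let $F:W\to R(b,I)$ be a holomorphic covering of degree $\delta$ from an annulus $W\subset\C$ enclosing $b'$. If $\log|F(y)-b|$ is farther than $\delta K_0$ from the ends of $I$, then
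\begin{equation}\label{eq:mono}
\left|\frac{(y-b')F'(y)}{F(y)-b}\mp\delta\right|<\eps\delta,
\end{equation}
with a sign that does not depend on $y$.
\end{lem}

\begin{proof}
Uniformize $W$ by a map $\psi$ with $F(\psi(w))=b+w^\delta$. After affine changes of coordinates, $b'=0$, $y=\psi(1)=1$, and $\psi$ is univalent on $\{e^{-K_0}<|w|<e^{K_0}\}$. These maps omit $0$, so they are locally bounded by Koebe's theorem. Any limit as $K_0\to\infty$ maps $\C^*$ to $\C^*$ with winding number $\pm1$. It is therefore univalent, and equal to $w^{\pm1}$.
\end{proof}

We will integrate \eqref{eq:mono} along lifts of circles and radial segments. Away from the ends of $I$, each concentric circle lifts to a curve of nearly constant height about $b'$, and differences of heights are divided by nearly $\pm\delta$. The region between two such curves lies in $W$.

\subsection{Necks and their returns}
Conjugate each $f_k$ so that it fixes $\infty$. Then preimages of subsets of $\C$ lie in $\C$. From now on we usually omit the index $k$. Choose a set $A\subset\C$ with $2\leq\#A\leq 2d$ that contains the finite critical values of $f$, and put
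$$A^m=\C\cap\bigcup_{0\leq j\leq m}f^j(A),\qquad\text{so that}\qquad \#A^m\leq 2d(m+1).$$

Let $B=A^m$ for a fixed $m$. A \textbf{neck} of $B$ is an annulus $R(b,I)$ with $b\in B$ and with $I$ maximal subject to $R(b,I)\cap B=\varnothing$. There are at most $(\#B)^2$ necks. Listing them for each $k$, we obtain finitely many sequences of necks; we treat other collections of bounded cardinality in the same way. A neck is \textbf{long} if $|I|\to\infty$.

A \textbf{return} of a neck $R$ at time $n$ is a component $W$ of $f^{-n}(R)$ that covers $R$ without branching, is disjoint from $B$, and encloses the same points of $B$ as $R$ does. Write $\delta(W)$ for its degree.

\begin{prop}\label{prop:returns}
Let $R$ be a long neck, and fix $n\geq1$. There is a set $\mathcal W$ of returns at time $n$, containing all but at most two of them, for which $\lambda=\sum_{W\in\mathcal W}\delta(W)^{1-s}$ has the following properties for most $k$:
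\begin{enumerate}
\item $\lambda\leq\Sigma_n$;
\item $f$ has a horseshoe of period $n$ and weight $\lambda-o(1)$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $R=R(b,I)$. If $I$ is infinite, then $R$ is a disk punctured at $b$ or at $\infty$. A return is then a punctured disk that separates $B\cup\{\infty\}$ in the same way. Since $\#B\geq2$, it has the same puncture. So there is at most one return, and we take $\mathcal W=\varnothing$.

Suppose that $I=(\alpha,\beta)$ is finite, and put $u(z)=(\log|z-b|-\alpha)/(\beta-\alpha)$. Let $W$ be a return. By Lemma~\ref{lem:annulus} with $b'=b$, the circle $\{u=v\}$, for $0<v<1$, lifts in $W$ to a curve of nearly constant height. This height lies within $o(1)$ of $I$, because the curve separates a point of $B$ at height $\alpha$ from one at height $\beta$. Hence there is an affine map $\tau_W:[0,1]\to[0,1]$ of slope $\pm1/\delta(W)$ such that
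$$y\in W\ \text{ and }\ u(f^n(y))\to v\in(0,1)\quad\Longrightarrow\quad u(y)\to\tau_W(v).$$
For every compact interval $I'$ inside $\tau_W((0,1))$, the annulus $\{u\in I'\}$ lies in $W$ for most $k$. The open intervals $\tau_W((0,1))$ are therefore disjoint. Let $\mathcal W$ consist of the returns with $\tau_W([0,1])\subset(0,1)$. This omits at most two.

If $W\in\mathcal W$, then $\delta(W)\geq2$, and $\tau_W$ has a fixed point $v_W\in\tau_W((0,1))$. The intermediate value theorem gives $z_0\in W$ with $u(z_0)\to v_W$ and $|f^n(z_0)-b|=|z_0-b|$. By \eqref{eq:mono}, the limit of $f^n$ in the frame $z\mapsto(z-b)/(z_0-b)$ has the form $cz^{\pm\delta(W)}$ with $|c|=1$. Its pressure is $(1-s)\log\delta(W)$. The numbers $v_W$ are distinct, so the frames are distinct, and (1) follows.

For (2), choose $\theta>0$ with $\tau_W([0,1])\subset(\theta,1-\theta)$ for all $W\in\mathcal W$, and let $U=\{\theta<u<1-\theta\}$. Each point of $U$ has $\delta(W)$ preimages in $W$. They lie in $U$, and the derivative at each is $\delta(W)+o(1)$ in the metric $|dz|/|z-b|$.
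\end{proof}

\section{Rescaling limits produce horseshoes}
\label{sec:lower}

Here we carry out Step~1. Let $P_*$ be the supremum of $0$ and of all $q$ for which there is an $n$ such that most $f_k$ have a horseshoe of period $n$ and weight $e^{nq}$. By \eqref{eq:horse},
\begin{equation}\label{eq:Pstar}
P_*\leq\lim_k P^+(f_k,s)\leq\log d.
\end{equation}

\begin{lem}\label{lem:single}
If $M\in\RR_n$, then $P(g_{M,n},s)\leq nP_*$.
\end{lem}

\begin{proof}
Let $F_k=M_kf_k^nM_k^{-1}$, with limit $g$ and set of holes $H$. We may assume $P(g,s)>0$. Take $0\leq q<P(g,s)$ and the branches $\varphi_i$ from (P2), and write $\varphi_w$ for the composition along a word $w$.

For large $j$, the set $E=\bigcup_{i\leq jN}g^i(H)$ has $O(j)$ points. The sets $\varphi_w(D)$ for words of equal length are disjoint, so one of them with $|w|=O(\log j)$ misses $E$. It contains a closed round disk $\overline U$ of radius $j^{-O(1)}$, centered at the image under $\varphi_w$ of the fixed point of $\varphi_1$. Appending $O(\log j)$ letters $1$ to $w$, we get a word $w'$ with $\varphi_{w'}(\overline D)\subset U$.

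The branches $\varphi_{w'}\circ\varphi_v$ with $|v|=j-|w'|$ map $\overline U$ into $U$. They make $U$ a horseshoe for $g$ of period $jN$ and weight $e^{jNq-O(\log j)}$. As $\overline U$ misses $E$, the orbits along these branches avoid $H$. Thus $F_k^{jN}\to g^{jN}$ uniformly near their images, and $U$ is a horseshoe of nearly the same weight for most $F_k$. Letting $j\to\infty$ gives $q\leq nP_*$.
\end{proof}

\begin{prop}\label{prop:lower}
There is $C=C(d)$ such that $\Sigma_n\leq Cn^3e^{nP_*}$ for all $n$. In particular, $p\leq P_*$.
\end{prop}

\begin{proof}
Put $B=A^{2n}$. The set $B\cup\{\infty\}$ contains the critical values of $f^n$ and their images under $f^n$. Let $M\in\RR_n$ and $g=g_{M,n}$. By Lemma~\ref{lem:regular}, the limit of $M_k(B\cup\{\infty\})$ contains the critical values of $g$, so it has at least two points. If it has three, then $M$ is determined by a triple in $B\cup\{\infty\}$. There are $O(n^3)$ such frames, and each contributes at most $e^{nP_*}$ by Lemma~\ref{lem:single}.

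Suppose that the limit has exactly two points. We may take them to be $0$ and $\infty$, and take $M_k(z)=(z-b)/r$ with $b\in B$ and $r>0$. The circle $\gamma=\{|z-b|=r\}$ then lies in a long neck $R=R(b,I)$, at a distance tending to infinity from its ends. The critical values of $g$ are $0$ and $\infty$, and each is a limit of critical values of $f^n$ in this frame. If $g(0)$ or $g(\infty)$ were different from $0$ and $\infty$, Lemma~\ref{lem:regular} would exhibit it as a third limit point. A map branched only over $0$ and $\infty$ is a power of a M\"obius transformation. Hence $g(z)=cz^{\pm\delta}$, and $M$ contributes $\delta^{1-s}\leq1$.

Let $W$ be the component of $f^{-n}(R)$ containing $\gamma$. It is an annulus covering $R$ with degree $\delta$, and $\gamma$ is essential in it. The pair $(R,W)$ determines $M$. Indeed, suppose that radii $r<r'$ give the same pair. Then $f^n-b$ has no zero or pole between the two circles, so the circular mean of $\log|f^n-b|$ is an affine function of height there, of slope $\pm\delta$. On both circles it equals the height up to $O(1)$. Since $\delta\geq2$, the ratio $r'/r$ is bounded.

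For a given $R$, at most $\#B$ of the components $W$ meet $B$, and the others are returns. By Proposition~\ref{prop:returns}(2), the frames attached to $R$ contribute at most $\#B+2+e^{nP_*}$. There are $O(n^2)$ necks.
\end{proof}

\section{Counting backward orbits}
\label{sec:upper}

In this section we prove the upper bound. Fix $q>p$. Then $q>0$, and $\sum_n e^{-qn}\Sigma_n<\infty$; each term is finite by Proposition~\ref{prop:lower}. Fix an integer $J$ with
\begin{equation}\label{eq:J}
4d^2(J+1)\sum_{j>J}e^{-qj}\leq\frac12,\qquad\text{and put}\qquad\eta=2^{-J-5}.
\end{equation}
Constants denoted by $C$ may depend on $s$, $q$, $J$ and the sequence. They do not depend on $k$ or on the time bounds $N$ below. We measure derivatives relative to the distance to $A$:
$$\rho(z)=\dist(z,A),\qquad\|Df^n(y)\|=|(f^n)'(y)|\,\frac{\rho(y)}{\rho(f^n(y))}.$$

\subsection{Orbits that start in a long annulus}\label{sec:deep}
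A point $x\in\C\smallsetminus A$ is \textbf{$(m,K)$-deep} if, for some $a\in A$ nearest to $x$, the annulus
$$\Omega=\{z: e^{-K}\rho(x)<|z-a|<e^K\rho(x)\}$$
is disjoint from $A^m$.

\begin{prop}\label{prop:deep}
There is $C$ with the following property. For every $N$ there are $m$ and $K$ such that, for most $k$ and all $(m,K)$-deep points $x$,
$$\sum_{n=0}^Ne^{-qn}\sum_{f^n(y)=x}\|Df^n(y)\|^{-s}\leq C.$$
\end{prop}

\begin{proof}
Put $B=A^J$ and $m=J+N$. Let $\gamma$ be the circle about $a$ through $x$. For $n\leq N$, a component $\gamma'$ of $f^{-n}(\gamma)$ has some degree $\delta(\gamma')\leq d^N$. It lies in an annulus $\Omega'$ that covers $\Omega$ and misses $B$. Let $b$ be any point enclosed by $\Omega'$. If $K$ is large, Lemma~\ref{lem:annulus} gives
$$|y-b|\,|(f^n)'(y)|\geq\tfrac12\,\delta(\gamma')\,\rho(x)\qquad(y\in\gamma'),$$
and it shows that $\Omega'$ contains a round annulus centered at $b$ extending as far as we wish on both sides of $\gamma'$. Thus $\rho(y)\geq\frac12|y-b|$, and $\|Df^n(y)\|\geq\delta(\gamma')/4$ for each preimage $y\in\gamma'$ of $x$. If $\gamma'$ encloses no point of $A$, then $\rho(y)/|y-b|$ is large, and we can arrange that $\|Df^n(y)\|\geq d^N$. These preimages contribute at most $\sum_ne^{-qn}$. It remains to bound
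$$Z=\sum_{n=0}^Ne^{-qn}\sum_{\gamma'}\delta(\gamma')^{1-s},$$
where $\gamma'$ runs over the components of $f^{-n}(\gamma)$ that enclose a point of $A$.

To each component $\gamma'$ of $f^{-n}(\gamma)$ with $n\leq N$, we attach a set $X(\gamma')\supset\gamma'$ that misses $B$. If $\gamma'$ encloses no point of $B$, it is the closed Jordan domain bounded by $\gamma'$. Otherwise it is a neck of $B$ in which $\gamma'$ is essential. Such a neck exists by the previous paragraph. We take $K$ so large that it is wider than every neck of $B$ that is not long.

Now fix a term of $Z$, and write $\gamma_i=f^i(\gamma')$, so that $\gamma_n=\gamma$. We pass from $\gamma_n$ down to $\gamma_0$ by a sequence of moves. A move from $\gamma_i$ to $\gamma_{i-j}$ has weight $e^{-qj}\delta^{1-s}$, where $\delta$ is the degree of $f^j:\gamma_{i-j}\to\gamma_i$. The term of $Z$ is the product of the weights. Since $s\geq1$, a move of length $j$ has weight at most $e^{-qj}$. Having reached $\gamma_i$ with $i>0$, pull back $X(\gamma_i)$ along $\gamma_{i-1},\dots,\gamma_0$.

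\smallskip\noindent
\textbf{Case 1: some pullback meets $A$.} Suppose that this first happens after $j$ steps, and move to $\gamma_{i-j}$. We have $j>J$ because $X(\gamma_i)$ misses $A^J$. The $j$th pullback covers $X(\gamma_i)$ without branching, so it contains only one component of $f^{-j}(\gamma_i)$. Given $\gamma_i$ and $j$, there are thus at most $\#A$ possible moves. By \eqref{eq:J}, all moves of this kind from $\gamma_i$ have total weight at most $\frac12$.

\smallskip\noindent
\textbf{Case 2: no pullback meets $A$.} Then $R=X(\gamma_i)$ is a neck; otherwise $\gamma_0$ would bound a disk in $\C\smallsetminus A$. Let $i-j$ be the least index with $X(\gamma_{i-j})=R$. Move to $\gamma_{i-j}$, and then one step further if $i-j>0$. If $j\geq1$, the pullback $W$ of $R$ containing $\gamma_{i-j}$ is an unbranched cover, and it determines $\gamma_{i-j}$. This curve is essential in both $W$ and $R$, so either $W$ meets $B$ or $W$ is a return. By Proposition~\ref{prop:returns}(1), for most $k$ all moves of this kind from $\gamma_i$ have total weight at most
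$$C_1=(1+d)\Big(1+\sum_{j\geq1}e^{-qj}\big(2d(J+1)+2+\Sigma_j\big)\Big).$$
The proposition is used for finitely many necks and times, so the set of $k$ does not depend on $x$.

\smallskip
After a move of the second kind, the neck $R$ does not occur again. So there are at most $S=4d^2(J+1)^2$ such moves. Before, between, and after them come strings of moves of the first kind, and the strings from a given curve have total weight at most $2$. Therefore $Z\leq\sum_{l\leq S}2^{l+1}C_1^l$, which is independent of $N$.
\end{proof}

\subsection{Orbits that return to a small disk}\label{sec:disk}
For $z\in\C\smallsetminus A$, put $D_z=D(z,\eta\rho(z)/100)$ and $D_z^*=D(z,\eta\rho(z)/2)$. Let $\Phi_n(z)$ be the set of branches $\varphi$ of $f^{-n}$ on $D_z^*$ such that $\varphi(D_z^*)$ misses $A$ and $\varphi(D_z)$ meets $D_z$.

\begin{prop}\label{prop:disk}
There is $C$ such that, for every sequence of points $z=z_k$, every $N$, and most $k$,
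$$\sum_{n=0}^Ne^{-qn}\sum_{\varphi\in\Phi_n(z)}|\varphi'(z)|^s\leq C.$$
\end{prop}

\begin{proof}
It suffices to bound the inner sum by $C(1+\Sigma_n)$ for each $n\geq1$ and most $k$. Work in the affine frame in which $D_z^*=\D$. Each $\varphi\in\Phi_n(z)$ omits a point of modulus $2/\eta$ and sends some point of $\frac1{50}\D$ into $\frac1{50}\D$. By Koebe's theorems, $|\varphi'(0)|\leq C$. If $|\varphi'(0)|\geq1/100$, the image of $\varphi$ contains a disk of definite radius centered in $\frac1{50}\D$. The images are disjoint, so there are boundedly many such branches.

The remaining branches map $\frac12\D$ into $\frac14\D$. Those with constant limit contribute $o(1)$. The others converge to distinct inverse branches of the limit $G$ of $f^n$ in this frame. If there are at least two, then $\deg G\geq2$ and the frame belongs to $\RR_n$. In that case $\frac12\D$ is a horseshoe for $G$ of period $1$ and weight $(4/27)^s\sum\lim|\varphi'(0)|^s$. By \eqref{eq:horse}, this weight is at most $e^{P(G,s)}\leq\Sigma_n$.
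\end{proof}

\subsection{Free times}\label{sec:free}
Let $y_0,\dots,y_n$ be an orbit of $f$ in $\C\smallsetminus A$. Let $r_i$ be the largest radius for which $D(y_i,r_i)$ and its pullbacks along $y_{i-1},\dots,y_0$ all miss $A$. These pullbacks are univalent. Clearly $r_i\leq\rho(y_i)$, with equality for $i=0$. For $i'\leq i$, put
$$w(i',i)=\frac{r_i}{r_{i'}\,|(f^{i-i'})'(y_{i'})|}.$$
This quantity is multiplicative along the orbit. Call the time $i$ \textbf{free} if $r_i\geq\eta\rho(y_i)$. Koebe's $\frac14$-theorem and the definition give
\begin{equation}\label{eq:w}
w(i',i)\leq4\ \text{ always},\qquad w(i',i)\leq\eta^{-1}\|Df^{i-i'}(y_{i'})\|^{-1}\ \text{ if $i'$ is free}.
\end{equation}

For $x\in\C$ and $j>J$, let $E_j(x)$ be the set of points $\varphi(x)$, where $\varphi$ is a branch of $f^{-j}$ on a disk $D(x,\frac12|x-v|)$ with $v\in A^J\smallsetminus\{x\}$, and the image of $\varphi$ meets $A$. Branches on one disk have disjoint images, so
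\begin{equation}\label{eq:E}
\#E_j(x)\leq\#A^J\cdot\#A\leq4d^2(J+1).
\end{equation}

\begin{lem}\label{lem:free}
For each time $i$, either there is a free time in $[i-J,i]$, or $y_{i-j}\in E_j(y_i)$ for some $j$ with $J<j\leq i$.
\end{lem}

\begin{proof}
For $j\leq i$, let $R_j$ be the largest radius for which $D(y_i,R_j)$ and its first $j$ pullbacks miss $A$. Then $\rho(y_i)=R_0\geq R_1\geq\dots\geq R_i=r_i$. The branch $\varphi_j$ of $f^{-j}$ with $\varphi_j(y_i)=y_{i-j}$ is univalent on $D(y_i,R_{j-1})$, and it has no pole because $\infty$ is fixed. If $R_j<R_{j-1}$, then $\varphi_j$ takes a value in $A$ on the circle of radius $R_j$. So each $R_j$ is the distance from $y_i$ to some point of $A^j$.

Put $J'=\min\{J,i\}$. If $r_i<\frac12R_{J'}$, then $J'=J$. The first $j$ with $R_j<\frac12R_J$ satisfies $j>J$ and $y_{i-j}\in E_j(y_i)$.

Suppose that $r_i\geq\frac12R_{J'}$. Let $j\leq J'$ be the last index with $R_j\leq\frac12R_{j-1}$, or let $j=0$ if there is none. Then $r_i\geq2^{-J-1}R_j$. If $j=0$, the time $i$ is free. Otherwise $\varphi_j$ is univalent on $D(y_i,2R_j)$, and Koebe's growth theorem gives $\rho(y_{i-j})\leq4R_j|\varphi_j'(y_i)|$. Hence
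$$r_{i-j}\geq\tfrac14r_i|\varphi_j'(y_i)|\geq2^{-J-5}\rho(y_{i-j}),$$
and $i-j$ is free.
\end{proof}

An \textbf{excursion} from a point $x$ is a backward orbit made of one arbitrary step, then any number of jumps $z\mapsto z'\in E_j(z)$ with $j>J$, and then at most $J$ arbitrary steps. Repeated use of Lemma~\ref{lem:free} shows that, from any time $i>0$, our orbit follows an excursion back to a free time $i'<i$. By \eqref{eq:J} and \eqref{eq:E}, for every $x$,
\begin{equation}\label{eq:exc}
\sum_{\text{excursions from }x}e^{-q\cdot\text{length}}\leq 2d\,(1+d+\dots+d^J).
\end{equation}

\subsection{Proof of Theorem A}\label{sec:proofA}
Choose a large integer $N_1$, and take $m$ and $K$ from Proposition~\ref{prop:deep} with $N=N_1$. If $x\notin A$ is not $(m,K)$-deep, there are $a\in A$ and $b\in A^m\smallsetminus\{a\}$ with
$$e^{-K}|b-a|\leq\rho(x)=|x-a|\leq e^K|b-a|.$$
So these points are covered by $S$ disks $D_z$, with $S$ independent of $k$. Assign to each such point one disk that contains it. Now choose $N_2$ much larger than $S$. For most $k$, Proposition~\ref{prop:deep} holds, and Proposition~\ref{prop:disk} holds for all $S$ disks with $N=N_2$. Fix such a $k$.

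By the Borel--Cantelli lemma, almost every $x\in\C$ satisfies $\dist(x,A^n)\geq c\,n^{-2}$ for all $n\geq1$ and some $c>0$. Fix such an $x$ for which (P1) holds. For an orbit $y_0,\dots,y_n=x$ we have $r_n\geq c\,n^{-2}$, and $\rho(y_0)/(1+|y_0|^2)$ is bounded. So the spherical derivative satisfies $|Df^n(y_0)|^{-1}\leq c'n^2w(0,n)$, with $c'$ independent of $n$ and of the orbit. Therefore
\begin{equation}\label{eq:tree}
P(f,s)\leq\limsup_{n\to\infty}\frac1n\log\sum_{f^n(y_0)=x}w(0,n)^s.
\end{equation}

We divide each orbit into blocks, working backward from time $n$. The first block is an excursion to a free time. Having reached a free time $i>0$, choose a free time $i'\leq i$ as follows.
\begin{itemize}
\item If $y_i$ is deep, let $i'$ be the least free time with $i'\geq i-N_1$.
\item Otherwise, let $D_z$ be the disk assigned to $y_i$, and let $i'$ be the least free time with $i'\geq i-N_2$ and $y_{i'}\in D_z$.
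\end{itemize}
The next block runs from $i$ to $i'$ and then, if $i'>0$, along an excursion to a free time $i''<i'$.

There are few blocks. A block of the first type has length greater than $N_1$ unless it is the last block, by the minimality of $i'$. For the same reason, two blocks of the second type that use the same disk begin more than $N_2$ apart. So the number of blocks is at most
$$l_n=\frac n{N_1}+\frac{Sn}{N_2}+S+2.$$

Next we bound the contribution of a block to $e^{-qn}w(0,n)^s$. We use the first inequality of \eqref{eq:w} on the excursion, and the second between $i'$ and $i$. The resulting bound depends only on the points of the block, and we sum it over all possible blocks starting from a given point $y_i$. The excursion is controlled by \eqref{eq:exc}. If $y_i$ is deep, the part from $i$ to $i'$ is controlled by Proposition~\ref{prop:deep}. If $y_i$ is not deep, then $D(y_i,r_i)\supset D_z^*$, because $i$ is free. Thus $y_{i'}=\varphi(y_i)$ for some $\varphi\in\Phi_{i-i'}(z)$. Koebe's theorem gives $\|Df^{i-i'}(y_{i'})\|^{-1}\leq2|\varphi'(z)|$, and Proposition~\ref{prop:disk} applies. In every case the sum is at most a constant $C\geq2$ that does not depend on $N_1$ or $N_2$. Hence
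$$e^{-qn}\sum_{f^n(y_0)=x}w(0,n)^s\leq\sum_{l\leq l_n}C^l\leq C^{l_n+1}.$$
With \eqref{eq:tree}, this shows that for most $k$
$$P(f_k,s)\leq q+\Big(\frac1{N_1}+\frac S{N_2}\Big)\log C.$$
Let $N_2\to\infty$, then $N_1\to\infty$, and then $q\to p$. Together with Proposition~\ref{prop:lower} and \eqref{eq:Pstar}, we obtain
\begin{equation}\label{eq:all}
\lim_kP^+(f_k,s)\leq p\leq P_*\leq\lim_kP^+(f_k,s).
\end{equation}
This proves Theorem~A. \qed

\begin{cor}\label{cor:unif}
Given $d\geq2$, $s\geq1$ and $\eps>0$, there is $N$ such that every $f\in\Rat_d$ with $P(f,s)>\eps$ has a horseshoe of some period $n\leq N$ and weight $e^{n(P(f,s)-\eps)}$.
\end{cor}

\begin{proof}
Otherwise choose $f_k$ for which the conclusion fails with $N=k$. For this sequence $P_*\leq\lim_kP(f_k,s)-\eps$, contrary to \eqref{eq:all}.
\end{proof}

\section{1-parameter families and the dimension of the Julia set}
\label{sec:families}

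We first pass from pressure to dimension. The function $p$ is a limit of nonincreasing convex functions, so it is continuous on $(1,\infty)$. It is also right continuous at $1$, because the functions $P^+(f_k,\cdot)$ are convex and bounded by $\log d$ on $[0,\infty)$. It vanishes at $2$. Let $s_*\in[1,2]$ be its least zero.

\begin{cor}\label{cor:dim}
Suppose that there is $\chi_0>0$ such that, for every $k$, each cycle in $J(f_k)$ has Lyapunov exponent at least $\chi_0$. Then $\lim_k\max\{1,\dim_HJ(f_k)\}=s_*$.
\end{cor}

\begin{proof}
By \cite{PRS03}, each $f_k$ satisfies the topological Collet--Eckmann condition, and $\chi(\nu)\geq\chi_0$ for every invariant probability measure $\nu$ on $J(f_k)$. For such maps, $\dim_HJ(f_k)$ equals the hyperbolic dimension \cite{PRL}, which is the zero of $P(f_k,\cdot)$ \cite{PRS04}. If $1\leq s<s_*$, then $P(f_k,s)>0$ for most $k$, by Theorem~A. If $s>s_*$, then
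$$P(f_k,s)\leq P^+(f_k,s_*)-(s-s_*)\chi_0<0$$
for most $k$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $t_k\to0$ and $f_k=f_{t_k}$. The frames in $\RR_n$ correspond to the repelling type~II fixed points of $f^n$; compare \cite{Kiwi,FG2}. We recall why. Choose compatible roots of each $t_k$, so that convergent Puiseux series can be evaluated along the sequence. A type~II point $\zeta$ is sent to the Gauss point by an affine map whose coefficients are Puiseux polynomials. This defines a frame, and distinct points define distinct frames. The limit of $f_k^n$ in the frame is the reduction of $f^n$ in this coordinate. It has degree at least $2$ exactly when $\zeta$ is a repelling fixed point, and then it is $T_\zeta f^n$.

Conversely, let $M\in\RR_n$. The map $g_{M,n}$ has three repelling periodic points whose cycles avoid the holes. They are limits of periodic points of $f_{t_k}$ of fixed periods. For most $k$, these are the values of three fixed convergent Puiseux series, one of which may be $\infty$. The M\"obius transformation sending them to $0,1,\infty$ represents $M$, so $M$ comes from a type~II point.

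Thus $p(s)$ depends neither on $t_k$ nor on the ultrafilter, and the first assertion follows from Theorem~A.

Suppose that $f_t$ is hyperbolic for $0<|t|<1$. The least exponent of a point of $J(f_t)$ fixed by $f_t^n$ is locally a minimum of finitely many positive harmonic functions of $t$. It is therefore positive and superharmonic on the punctured disk. By the minimum principle, it is bounded below on $0<|t|\leq\frac12$ by its minimum on $|t|=\frac12$. Expansion is uniform on that circle, so this bound may be taken positive and independent of $n$. Corollary~\ref{cor:dim} now applies.
\end{proof}

\section{The dimension of the maximal measure}
\label{sec:measure}

In this section we prove Theorem~C. We no longer assume that $\infty$ is fixed.

\subsection{Degenerations with bounded exponent}
Suppose that $f_k$ diverges in $\Md$. Favre and Gong \cite{FG1} show that, after conjugation, the sequence defines a map $f$ of degree $d$ without potential good reduction over a complete algebraically closed field of residue characteristic $0$. Elements of this field are represented by sequences $(z_k)$, with absolute value $\lim|z_k|^{\eps_k}$ for a suitable $\eps_k\to0$. They also show that $\eps_kL(f_k)$ converges to the Lyapunov exponent of $f$. For a divergent meromorphic family the same statements hold over $\LL$, with $1/\log|t|^{-1}$ in place of $\eps_k$ \cite{Favre}.

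By \cite[Th\'eor\`eme~C]{FRL}, either $f$ has positive exponent or $f$ is \textbf{affine Bernoulli}. In the first case the complex exponent tends to infinity. In the second, there is a segment $I$ of finite length in $\Berk$ whose preimage is a union of $m\geq2$ subsegments $I_1,\dots,I_m$ with disjoint interiors, listed in order. Each $I_i$ maps affinely onto $I$ with an integer factor $d_i$, and $\sum d_i=d$. Comparing lengths shows that $\dd=(d_1,\dots,d_m)$ is admissible.

We translate the second case into complex terms. We may shrink $I$ to the convex hull of the Julia set. Its endpoints then land on repelling cycles, so they are of type~II \cite[Ch.~10]{BR}. Choose coordinates in which $I$ joins the disks $|z|\leq1$ and $|z|\leq e^c$. For a family, this can be done meromorphically in a root of $t$. Put $\Lambda=c/\eps_k$, or $\Lambda=c\log|t|^{-1}$, and let
$$u(z)=\frac{\log|z|}{\Lambda},\qquad\psi(z)=\log\left|\frac{zf_k'(z)}{f_k(z)}\right|.$$
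Identify $I$ with $[0,1]$, and let $\tau_i:[0,1]\to I_i$ be the inverse of $f$, of slope $\pm1/d_i$. A disk branching off $I$ at an interior point of $I_i$ misses $f^{-1}(I)$. Its image branches off the interior of $I$, and so it contains neither $0$ nor $\infty$. Hence, along the zeros and poles of $f_k$, the function $u$ has no limit in the interior of any $I_i$. Factoring $f_k$, we find for $0<v<1$ that
\begin{equation}\label{eq:bern}
u(z_k)\to\tau_i(v)\quad\Longrightarrow\quad u(f_k(z_k))\to v\ \text{ and }\ \psi(z_k)\to\log d_i.
\end{equation}
The circle $\{u=v\}$ thus has a preimage curve of degree $d_i$ near each level $\tau_i(v)$. Since $\sum d_i=d$, it has no others. Write $\mu_k=\mu_{f_k}$. By invariance, $L(f_k)=\int\psi\,d\mu_k$.

\begin{lem}\label{lem:beta}
The limit $\beta$ of the measures $u_*\mu_k$ on $[-\infty,\infty]$ has no atoms, and $\beta(I_i)=d_i/d$.
\end{lem}

\begin{proof}
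For small $\eps$, the disk $\{u<\eps/2d\}$ lies inside the innermost preimage curve of the circles $\{u=\eps\}$ and $\{u=1-\eps\}$. The inside of that curve maps with degree $d_1$ onto $\{u<\eps\}$ or $\{u>1-\eps\}$. We use $f_k^*\mu_k=d\,\mu_k$, pass to the limit, and let $\eps\to0$. This gives
$$\beta([-\infty,0])\leq\frac{d_1}d\max\big\{\beta([-\infty,0]),\,\beta([1,\infty])\big\}.$$
The same bound holds for $\beta([1,\infty])$ with $d_m$ in place of $d_1$, so both masses vanish. Now \eqref{eq:bern} gives $\beta=\sum_i(d_i/d)\,(\tau_i)_*\beta$. The summands are carried by disjoint open intervals, so there is no atom of largest mass, and hence no atom.
\end{proof}

\subsection{A lower bound for sequences}
By \eqref{eq:bern} and Lemma~\ref{lem:beta}, the function $\psi$ converges in distribution to a variable with mean $\ell(\dd)$. It is not bounded below, so we must rule out a loss of exponent near the critical points.

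\begin{prop}\label{prop:seq}
If the limit of $f_k$ is affine Bernoulli with factors $\dd$, then $\lim_kL(f_k)\geq\ell(\dd)$.
\end{prop}

\begin{proof}
Let $\hat\mu_k$ be the natural extension of $\mu_k$ to backward orbits $(x_0,x_{-1},\dots)$. Given $x_0$, the $d^j$ values of $x_{-j}$ are equally likely. Let $V$ consist of $0$, $\infty$, and the critical values of $f_k$. Let $G$ be the set of backward orbits along which $D=D(x_0,|x_0|/2)$ and all its pullbacks miss $V$.

Fix $J$. Since $\beta$ has no atoms, the probability that $D$ meets $\bigcup_{j\leq J}f_k^j(V)$ tends to $0$. If it does not meet this set, a pullback can first meet $V$ only at a step $j>J$. That pullback is univalent, so this has probability at most $2d\cdot d^{-j}$. As $J$ is arbitrary, $\hat\mu_k(G)\to1$.

On $G$, the pullbacks of $D$ are univalent and omit $0$ and $\infty$. By Koebe's $\frac14$-theorem,
$$\sum_{i=1}^j\psi(x_{-i})=\log\frac{|x_{-j}|\,|(f_k^j)'(x_{-j})|}{|x_0|}\geq-\log8\qquad(j\geq1).$$
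Let $T$ be the first return time to $G$ in the backward direction. The measure $\hat\mu_k$ is ergodic, so Kac's formula gives
$$L(f_k)=\int_G\,\sum_{i=1}^{T}\psi(x_{-i})\,d\hat\mu_k.$$
The integrand is at least $-\log8$. With probability tending to $1$ we have $T=1$, and then it equals $\psi(x_{-1})$. Fatou's lemma finishes the proof.
\end{proof}

\subsection{The exact limit for families}

\begin{prop}\label{prop:fam}
If a meromorphic family defines an affine Bernoulli map with factors $\dd$, then $L(f_t)\to\ell(\dd)$ as $t\to0$.
\end{prop}

\begin{proof}
The zeros and poles of $f_t$ in $\C^*$ are Puiseux series, so their heights $\log|z|$ are fixed multiples of $\Lambda$ up to $O(1)$. This sharpens \eqref{eq:bern}. If $\log|z|$ lies in $\Lambda I_i$ at a large distance $H$ from its ends, then
$$\log|f_t(z)|=\Lambda\,\tau_i^{-1}(u(z))+O(1),\qquad\psi(z)=\log d_i+O(e^{-H}).$$
Consider a point whose height lies in $[0,\Lambda]$ at a large distance $H$ from the ends. It has $d_i$ preimages with height in $\Lambda I_i$, at distance at least $H/d_i-O(1)$ from the ends of that interval.

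Since $d_*=\max d_i$ is less than $d$, we can choose $n=n(t)$ with $d_*^n=o(\Lambda)$ and $\Lambda=o(d^n)$. Let $\lambda$ be the uniform probability measure on the circle $\{u=\frac12\}$, and put $\lambda_n=d^{-n}(f_t^n)^*\lambda$. Then $\lambda_n$ gives mass $d_i/d$ to the heights in $\Lambda I_i$ at distance at least $\Lambda/(2d_*^n)-O(1)$ from its ends. This distance tends to infinity, so $\int\psi\,d\lambda_n\to\ell(\dd)$.

It remains to compare $\lambda_n$ with $\mu_{f_t}$. Let $F_t$ be a homogeneous lift of $f_t$, meromorphic in $t$, and let $\|(z,w)\|=\max\{|z|,e^{\Lambda/2}|w|\}$. Then $d^{-1}f_t^*\lambda-\lambda=dd^cU$ with $U=d^{-1}\log\|F_t\|-\log\|\cdot\|$. The coefficients of $F_t$ and the inverse of its resultant are bounded by a power of $|t|^{-1}$, so $\sup|U|=O(\Lambda)$. Hence
$$\mu_{f_t}-\lambda_n=dd^c\sum_{j\geq n}d^{-j}\,U\circ f_t^j$$
has a continuous potential of size $O(\Lambda d^{-n})=o(1)$. As $dd^c\psi$ is a signed sum of boundedly many unit point masses, $\int\psi\,d(\mu_{f_t}-\lambda_n)\to0$.
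\end{proof}

\subsection{Proof of Theorem C}
Recall that $\dim\mu_f=\log d/L(f)$. The convergence in (2) follows from the dichotomy above and Proposition~\ref{prop:fam}. The limit $0$ occurs for $z^d+1/t$. Given an admissible $\dd$, put $c_i=\sum_{j\leq i}1/d_j$ and consider
\begin{equation}\label{eq:ex}
f_t(z)=z^{d_1}\prod_{i=1}^{m-1}\Big(1+(t^{c_i}z)^{d_i+d_{i+1}}\Big)^{(-1)^i},
\end{equation}
with $t$ replaced by a power to clear denominators. Families of this form appear in \cite{FRL10,QY}. The degree is $d$. With $\Lambda=\log|t|^{-1}$, the induced map sends each interval $[c_{i-1},c_i]\subset[0,1]$ affinely onto $[0,1]$ with slope $(-1)^{i-1}d_i$. So it is affine Bernoulli with factors $\dd$. Its Julia set is not a point, and thus the family diverges in $\Md$. This proves (2).

By the dichotomy and Proposition~\ref{prop:seq}, the accumulation values of $\dim\mu_f$ at infinity lie in $[0,\Delta_d]$. By (2) they include both endpoints. The space $\Md$ is an irreducible affine variety of dimension at least $2$, so it has one end. The accumulation set of a continuous function at that end is connected. This proves (1).

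For (3), concavity of the logarithm gives
$$\log d-2\ell(\dd)=\sum_i\frac{d_i}d\log\frac d{d_i^2}\leq\log\sum_i\frac1{d_i}\leq0.$$
Equality holds throughout exactly when all $d_i$ equal $m$, and then $d=m^2$. If $d$ is not a square, then $\Delta_d<2$, so a sequence with $\dim\mu_{f_k}\to2$ is bounded in $\Md$. Its accumulation points are Latt\`es maps, by the theorems of Ma\~n\'e and Zdunik. If $d=m^2$, the family \eqref{eq:ex} with $\dd=(m,\dots,m)$ has a superattracting fixed point at $0$, and its dimension tends to $2$. \qed

\end{document}
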